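# Sharp thresholds for pathwise uniqueness of reflecting Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how regular a domain must be for normally reflecting Brownian motion to be a function of its driving noise. In the plane, pathwise uniqueness holds in all domains with Lipschitz constant $\kappa$ if and only if $\kappa\le1$. In dimension $d\ge3$, it holds in all $C^{1,\gamma}$ domains if and only if $\gamma\ge1/2$. This confirms a prediction of Bass and Burdzy and settles the endpoint. In our counterexamples, uniqueness fails from every starting point and on every interval $[0,t]$.

## 1. Introduction

Reflecting Brownian motion (RBM) in a Lipschitz domain $\Omega\subset\mathbb R^d$ is the diffusion associated with the Dirichlet form $(\frac12\int|\nabla u|^2,W^{1,2}(\Omega))$. Chen and Fukushima [CF09, CF16] studied how far local data determine its law, including its continuation through infinity after a time change. We take up the pathwise uniqueness question for the same process.

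From every $x\in\overline\Omega$, RBM solves the Skorokhod equation [BH90, BH91, FT]
$$X_t=x+W_t+\int_0^t\mathbf n(X_u)\,dL_u. \tag{1.1}$$
Here $W$ is a Brownian motion and $\mathbf n$ is the inward normal. The process $L$ is continuous and nondecreasing, increases only when $X\in\partial\Omega$, and charges no set of zero surface measure. *Pathwise uniqueness* means that two solutions on one filtered space, with the same $x$ and $W$, coincide.

**Known results.** Pathwise uniqueness holds in convex domains [Ta] and in $C^2$ domains [LS]. For rougher domains, the best previous results are as follows.

* In the plane, it holds when the Lipschitz constant is less than $1$ (Bass, Burdzy and Chen [BBC]) or equal to $1$ (Bass and Burdzy [BB06]).
* For $d\ge3$, it holds in $C^{1,\gamma}$ domains with $\gamma>1/2$ (Bass and Burdzy [BB08]).

Uniqueness for all $\gamma>0$ was asserted in [BH00], but the proof is incorrect [BB08, Remark 3.8]. Bass and Burdzy predicted failure for $\gamma<1/2$, and proved failure for an auxiliary equation in a half-space. There are also counterexamples for some three-dimensional Lipschitz domains [BBC] and for oblique reflection in a quadrant [BB24]. To our knowledge, none was known for normal reflection in a planar Lipschitz domain or in a $C^1$ domain.

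**New results.** Call $\Omega$ *non-strong* if, for every $x\in\overline\Omega$ and every $t>0$, the path $X|_{[0,t]}$ of RBM started at $x$ is not almost surely equal to a measurable function of $W$.

**Theorem 1.** *For every $\kappa>1$ there is a bounded non-strong planar domain whose boundary is locally a graph with Lipschitz constant at most $\kappa$.*

**Theorem 2.** *For every $d\ge3$ there is a bounded non-strong domain in $\mathbb R^d$ that is $C^{1,\gamma}$ for all $\gamma<1/2$.*

**Theorem 3.** *Pathwise uniqueness and strong existence hold in every $C^{1,1/2}$ domain.*

In a non-strong domain, two copies of RBM that are conditionally independent given $W$ solve (1.1) with the same noise. They differ before any given positive time with positive probability. Together with [BB06], the three theorems therefore give both equivalences in the abstract.

**Method.** We restart a pair of solutions near the diagonal many times, using perturbations of the noise whose total size tends to zero. The boundary carries small features at all scales, placed in the gaps of a Cantor set of positive measure. These features amplify the separation.

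In dimension three, an anisotropic ripple leaves one coordinate of the separation almost fixed and uses it to produce a much larger separation in another coordinate. In the plane, two slopes that differ by more than a right angle can reverse the order of the particles. Their separation in a harmonic coordinate is a martingale, so reversals increase its expected absolute value. We show that it gains a fixed factor at each scale.

Perturbing the equation to disprove strong existence goes back to Barlow [Ba]. The analysis of two-point motions at the diagonal is in the spirit of Le Jan and Raimond [LR], and the cascade of scales recalls Tsirelson's example [Ts]. For synchronous couplings in smooth planar domains, see [BCJ].

## 2. Preliminaries

Write $x=(\hat x,x_d)$. Let $D=\{x_d>\Phi(\hat x)\}$ with $\Phi$ Lipschitz, and let $h(x)=x_d-\Phi(\hat x)$ be the height. Positive constants $c,C$ may change from line to line. They do not depend on the scale index $k$ or on starting points.

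In $D$, equation (1.1) reads
$$dX=dW+(-\nabla\Phi(\hat X),1)\,d\ell,$$
where $\ell$ has Revuz measure $\frac12d\hat x$ on $\partial D$. The motion $W=\int1_D(X)\,dX$ is an adapted function of $X$.

Flattening the boundary and reflecting evenly, we get from Aronson's theorem [Ar]
$$ct^{-d/2}e^{-C|x-y|^2/t}\le p_t(x,y)\le Ct^{-d/2}e^{-c|x-y|^2/t}. \tag{2.1}$$
We use the following standard consequences, for $f\ge0$ and stopping times $\tau$:
$$P_x\Big(\sup_{u\le t}|X_u-x|>r\Big)\le Ce^{-cr^2/t}, \tag{2.2}$$
$$\Big\|\int_0^tf(h(X_u))\,du\Big\|_2\le C\sqrt t\int_0^\infty f,\qquad \|\ell_t\|_2\le C\sqrt t,\qquad E\ell_\tau\le C\sqrt{E\tau}. \tag{2.3}$$
In the first two bounds of (2.3), first moments come from (2.1), and second moments then follow from the Markov property. For the last bound, cut time into blocks of length $E\tau$.

**Couplings.** A *coupling* is a pair $(X,Y)$ of RBMs, each Markov with respect to a common filtration. It is *synchronous* if the driving motions agree. We always write $v=X-Y$. Couplings can be restarted and concatenated at stopping times, since RBM is a Feller process.

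Synchronous couplings exist from all pairs of points: take $X$ and $Y$ conditionally independent given $W$. Indeed, the conditional law of $Y|_{[0,t]}$ given $(X,W)$ then depends only on $W|_{[0,t]}$. Hence $X$ remains Markov in the joint filtration, and so does $Y$. These laws can be chosen measurably in the starting points.

**Steering.** Consider a chain of $N$ balls in which consecutive balls have comparable radii and overlap in a fixed proportion. Brownian motion follows the chain with probability at least $e^{-CN}$, in time at most $C$ times the sum of the squared radii. We call this *steering*. In a synchronous coupling, $v$ is constant while neither path touches the boundary.

## 3. A criterion for non-uniqueness

Let $\Gamma\subset\partial D$ be closed and of positive surface measure, and put $A_t=\int_0^t1_\Gamma(X)\,d\ell$. Let $s$ be a continuous function with
$$c|\hat x-\hat y|\le s(x,y)\le C|x-y|,$$
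and put $S_\delta=\inf\{t:s(X_t,Y_t)\ge\delta\}$. Call $(x,y)$ *$(b,\eta)$-admissible* if $\operatorname{dist}(x,\Gamma)\le b\eta$ and $s(x,y)\ge\eta$.

> **(H)** For all $b\ge1$ and $\nu>0$ there is $\delta>0$ with the following property. For arbitrarily small $\eta>0$, there is a stopping rule $\tau$ such that every synchronous coupling from a $(b,\eta)$-admissible pair has $\tau<\infty$ a.s. and
> $$\eta+EA_\tau\le\nu\,P(S_\delta\le\tau).$$

**Proposition 4.** *Assume (H). There is $z\in\Gamma$ such that, for every $d'\ge0$, every bounded Lipschitz domain $\Omega$ that agrees with $D\times\mathbb R^{d'}$ near $(z,0)$ is non-strong.*

**Proof.** Choose $z\in\Gamma$ so that $\hat z$ is a density point of the projection of $\Gamma$. Fix $t>0$ and a ball $O$ centred at $z$. Let $X^*$ denote RBM in $D$, stopped at time $t$ or on leaving $O$. We first show that $X^*$ is not a function of $W$, for a nonempty open set of starting points.

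*Step 1: starting points.* Let $T$ be the minimum of $t$ and the exit time from the concentric ball of half the radius. If $u$ is small and $|x-z|<\sqrt u$, then (2.1) gives $E_xA_u\ge c\sqrt u$. On the other hand,
$$E_x(A_u-A_{u\wedge T})\le C\sqrt u\,P_x(T<u)=o(\sqrt u).$$
So $E_xA_T>0$ for all $x\in D$ near $z$. Fix such an $x$.

*Step 2: an almost synchronous coupling.* Run two independent RBMs for time $(b_0\eta)^2$, the first starting in $\Gamma$. By (2.1) and (2.2), they end in a $(b,\eta)$-admissible pair with probability at least $1/2$, provided $b_0$ and then $b$ are large. Fix these constants and take $\nu,\delta,\eta,\tau$ as in (H).

Starting from $(x,x)$, repeat the following round.

1. Run synchronously until $X\in\Gamma$ (possibly forever).
2. Run independently for time $(b_0\eta)^2$.
3. If the pair is now admissible, run synchronously according to the rule $\tau$.

A round *succeeds* if $s\ge\delta$ at some time in phase 3. After the first success, run synchronously forever.

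Let $\pi$ be the conditional probability that a round succeeds, given the past at the end of its phase 1. By (H), $\pi\ge\eta/(2\nu)$. The functional $A$ does not increase in phase 1. Its expected increase is at most $C\eta\le C\nu\pi$ in phase 2, and at most $\nu\pi$ in phase 3.

The sum of $\pi$ over all rounds has expectation at most one. In particular, phase 2 is performed at most $2\nu/\eta$ times on average. If $W,W'$ drive $X,Y$, we obtain
$$EA_{S_\delta}\le C\nu,\qquad E\sup_u|W_u-W'_u|^2\le C\nu\eta. \tag{3.1}$$

*Step 3: separation.* By the strong Markov property,
$$E_xA_T\le C\nu+C\sqrt t\,P(S_\delta<T).$$
Fix $\nu$ small. Then $P(S_\delta<T)$ is bounded below independently of $\eta$. On this event, $\sup|X^*-Y^*|$ is at least a positive number depending only on $\delta$, $O$ and $s$.

Suppose that $X^*=\Psi(W)$ a.s. Then also $Y^*=\Psi(W')$. Both $W$ and $W'$ have Wiener law, and $W-W'\to0$ in probability as $\eta\to0$, by (3.1). Lusin's theorem gives $\Psi(W)-\Psi(W')\to0$ in probability, a contradiction.

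*Step 4: localisation.* Suppose that RBM in $\Omega$, from some starting point, is a function of its noise on $[0,2t]$. Condition at time $t$. Since the transition density is positive, RBM is then a function of its noise on $[0,t]$ from almost every starting point.

Choose a small neighbourhood $O\times O'$ of $(z,0)$ and such a starting point $(x,x')$ in it, with $x$ as in Step 1. Until it leaves $O\times O'$, the process is RBM in $D$ together with an independent Brownian motion $x'+W''$. With positive probability, $x'+W''$ stays in $O'$ until time $t$. On that event $X^*$ is a function of $(W,W'')$. Fixing a typical such path $W''$ makes $X^*$ a function of $W$, contrary to Step 3. ∎

## 4. The Cantor set

Put
$$r_k=\exp(-k^{3/2}),\qquad M_k=r_k/r_{k+1}=\exp\big(\tfrac32\sqrt k+o(1)\big).$$
Thus $M_k$ increases faster than every power of $k$ and slower than every exponential, and $M_{k+1}/M_k\to1$. All levels satisfy $k\ge k_0$, where $k_0$ is large.

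Define the sets $Q_k\subset\mathbb R^{d-1}$ of *level-$k$ centres* inductively, and then $K$, by
$$Q_k=\{q\in k^4r_k\mathbb Z^{d-1}:\operatorname{dist}(q,Q_j)\ge(2-1/k)j^2r_j\ \text{ for }k_0\le j<k\},$$
$$K=\{x:\operatorname{dist}(x,Q_j)\ge2j^2r_j\ \text{ for all }j\ge k_0\}.$$
The set $K$ is closed. Level $j$ removes at most a fraction $Cj^{-2}$ of the unit cube, so $K$ has positive measure. We need two more properties.

* **(L1)** Distinct centres of levels $j\le k$ are at least $j^2r_j$ apart.
* **(L2)** Suppose that $x\in K$, or that $x$ is a centre of level greater than $k$. Then every point of $k^4r_k\mathbb Z^{d-1}$ within $r_{k-1}/2$ of $x$ belongs to $Q_k$.

Property (L1) is immediate. Property (L2) follows from $j^2r_j/(k(k+1))\ge r_{k-1}/2$ for $j<k$.

## 5. Proof of Theorem 2

### 5.1 The domain

We work in $\mathbb R^3$. Define $\rho_k,\lambda_k,\varepsilon_k>0$ by
$$\rho_k=e^{-k^3},\qquad\lambda_k=\rho_{k+1},\qquad\varepsilon_k^2\lambda_kr_k=k\rho_{k-1}^2. \tag{5.1}$$
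Then
$$\rho_{k-1}=\lambda_k^{1-o(1)},\quad r_k=\lambda_k^{o(1)},\quad\varepsilon_k=\lambda_k^{1/2-o(1)},\quad\frac{\lambda_k\rho_{k-1}}{\rho_k^2}=e^{-6k}. \tag{5.2}$$

For each power of two $\mu\in[\rho_k/10,\rho_{k-1}]$, the level-$k$ pattern of *type* $(1,\mu)$ is
$$\varphi(\hat x)=\varepsilon_k\lambda_k\cos(x_1/\lambda_k)\cos(x_2/\mu).$$
Type $(2,\mu)$ is obtained by exchanging $x_1$ and $x_2$. There are $O(k^2)$ types. Assign them to the level-$k$ lattice points cyclically in the first coordinate. By (L2), each point of $K$ is within $Ck^6r_k$ of a level-$k$ centre of each type.

Fix $\zeta\in C_c^\infty(B(0,2))$ with $0\le\zeta\le1$ and $\zeta=1$ on $B(0,1)$. For $q\in Q_k$, let $\zeta_q=\zeta((\cdot-q)/r_k)$ and let $\varphi_q$ be the pattern assigned to $q$. Set
$$\Phi_k=\sum_{q\in Q_k}\zeta_q\varphi_q,\qquad\Phi=\sum_k\Phi_k.$$
The *patches* $B(q,2r_k)$ are disjoint. We have $\Phi=0$ on $K$ and $|\nabla\Phi|\le1$. Also $\|\Phi_k\|_{C^{1,\gamma}}\le C\varepsilon_k\lambda_k^{-\gamma}$, so $\Phi\in C^{1,\gamma}$ for every $\gamma<1/2$.

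We verify (H) with $\Gamma=K\times\{0\}$ and $s=|\hat v|$.

### 5.2 The horizontal push is almost a martingale

For a level-$k$ pattern and $i=1,2$, put
$$\omega=(\lambda_k^{-2}+\mu^{-2})^{1/2},\qquad\chi_i=-\omega^{-1}(\partial_i\varphi)e^{-\omega x_3}.$$
The function $\chi_i$ is harmonic. Define $B_i^k=\sum_{q\in Q_k}\zeta_q\nabla\chi_{q,i}$. On $\overline D$,
$$|B^k_i|\le C\varepsilon_ke^{-h/\lambda_k}. \tag{5.3}$$

**Lemma 5.** *From every starting point,*
$$-\int_0^t\partial_i\Phi_k(\hat X)\,d\ell=\int_0^tB_i^k(X)\cdot dW+e_t,\qquad\Big\|\sup_{t\le1}|e_t|\Big\|_2\le\lambda_k^{5/4}.$$

**Proof.** We drop $k$ and first work over one patch, writing $\zeta$ for its cutoff. The function
$$G=\frac{|\nabla\varphi|^2-\omega^2\varphi^2}{2\omega}=\sum_\xi G_\xi e^{\mathrm i\xi\cdot\hat x}$$
has at most nine Fourier terms. Its coefficients satisfy $|G_\xi|\le C\varepsilon^2\lambda$, and its nonzero frequencies satisfy $2/\mu\le|\xi|\le C/\lambda$. Put
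$$\tilde\chi_i=\sum_{\xi\ne0}|\xi|^{-1}\partial_i(G_\xi e^{\mathrm i\xi\cdot\hat x})e^{-|\xi|x_3},\qquad\psi=\zeta\chi_i+\zeta^2\tilde\chi_i.$$
The function $\tilde\chi_i$ is harmonic, and $\partial_3\tilde\chi_i=-\partial_iG$ at $x_3=0$. For $x_3\ge-\varepsilon\lambda$ and $n\le2$, its derivatives of order $n$ are $O(\varepsilon^2\lambda^{1-n}e^{-x_3/\mu})$.

By (5.1), $\lambda/r\le\varepsilon^2$. Expanding on the boundary $x_3=\zeta\varphi$ therefore gives
$$(-\nabla\Phi,1)\cdot\nabla\psi=\zeta\partial_i\varphi+\zeta^2\big(-\omega\varphi\,\partial_i\varphi+\omega^{-1}\nabla\varphi\cdot\nabla\partial_i\varphi-\partial_iG\big)+O(\varepsilon^3).$$
The bracket vanishes, so the right side is $\partial_i\Phi_k+O(\varepsilon^3)$. In $\overline D$ we also have
$$|\psi|\le C\varepsilon\lambda,\qquad|\Delta\psi|\le C\frac\varepsilon re^{-h/\rho_{k-1}},\qquad|\nabla\psi-\zeta\nabla\chi_i|\le C\varepsilon^2e^{-h/\rho_{k-1}}.$$
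Sum $\psi$ over the level-$k$ patches and apply Itô's formula. By (2.3) and (5.2), the error has norm at most
$$C\big(\varepsilon\lambda+\varepsilon\rho_{k-1}/r+\varepsilon^2\rho_{k-1}^{1/2}+\varepsilon^3\big)=\lambda^{3/2-o(1)}.\qquad∎$$

Over the *core* $B(q,r_k)$ of a patch of type $(1,\mu)$, direct differentiation gives
$$|B_1^k|=\varepsilon_ke^{-\omega x_3}\big(|\cos(x_2/\mu)|+O(\lambda_k/\mu)\big),\qquad|B_2^k|\le C\frac{\lambda_k}\mu\varepsilon_ke^{-\omega x_3}. \tag{5.4}$$

### 5.3 Passing from one scale to the next

Fix $b\ge1$. Say that the pair is in *state $k$* if
$$\operatorname{dist}(X,\Gamma)\le r_k,\qquad|\hat v|\ge\rho_k,\qquad v_3\le3b|\hat v|.$$

**Lemma 6.** *For large $k$, a synchronous coupling started in state $k$ reaches state $k-1$ by time $r_{k-1}^2$ with probability at least $M_k^{-3/4}$.*

**Proof.** We may assume $|\hat v_0|<\rho_{k-1}$. Let $S$ be the first time that $|\hat v|=\rho_{k-1}$. The coordinate $v_3$ increases only when $X\in\partial D$, and at such times
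$$v_3\le\Phi(\hat X)-\Phi(\hat Y)\le|\hat v|. \tag{5.5}$$
Hence $v_3\le3b\rho_{k-1}$ up to time $S$. We will prove
$$P(S\le k^Cr_k^2)\ge k^{-C}M_k^{-2/3}. \tag{5.6}$$
This suffices, because by (2.2) the probability that $X$ moves a distance $r_{k-1}/2$ in that time is $O(e^{-k})$.

*Step 1: leaving the finer patches.* Let $T$ be the first time that $X_3=r_k$, or $|X-X_0|=kr_k$, or $t=kr_k^2$. By (2.2), and by (2.1) applied in successive blocks of length $r_k^2$, the first alternative occurs except with probability $Ce^{-ck}$.

Until $T\wedge S$, neither path is over a patch of level at most $k$. Put $m=|\hat v_0|$. By Lemma 5, up to this time the component of $\hat v$ in its initial direction is $m+N_t+e_t$. Here $N$ is the sum of the martingale terms from levels $j>k$, which is defined for all times, and $P(\sup_{t\le1}|e_t|>\rho_k/6)\le e^{-k}$.

The Burkholder–Davis–Gundy inequality, (2.3), (5.3) and (5.1) give
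$$\|N_T\|_4\le C\sum_{j>k}\big(\varepsilon_j^2\lambda_j\sqrt k\,r_k\big)^{1/2}\le k^CM_k^{1/2}\rho_k.$$
The variable $\xi=m+N_T$ has mean $m\ge\rho_k$. By Hölder's inequality,
$$m/2\le E[\xi;\xi>m/2]\le k^CM_k^{1/2}m\,P(\xi>m/2)^{3/4}.$$
Thus, with probability at least $k^{-C}M_k^{-2/3}$, either $S\le T$, or at time $T$ we have $X_3=r_k$ and $|\hat v|\ge\rho_k/3$. We continue in the second case.

*Step 2: choosing a patch.* Suppose $|v_2|\ge|v_1|$; the other case is symmetric. Choose a power of two $\mu$ with $1\le|v_2|/\mu<2$. There is a level-$k$ centre $q$ of type $(1,\mu)$ within distance $Ck^6r_k$.

Steer $X$ to within $r_k/10$ of $(q,r_k)$, along $O(\log k)$ balls contained in $\{x_3\ge r_k/2\}$. This has probability at least $k^{-C}$ and takes time at most $k^Cr_k^2$. In this region $|\Phi|\le\varepsilon_k\lambda_k$, and $Y_3\ge X_3-3b\rho_{k-1}$. So neither path touches the boundary, and $v$ is unchanged.

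*Step 3: amplification.* Restart the clock, and write $\varepsilon,\lambda,r$ for $\varepsilon_k,\lambda_k,r_k$. Let $\sigma$ be the first time that one of the following occurs:

* (a) $|\hat v|=\rho_{k-1}$;
* (b) $\hat X$ leaves $B(q,3r/4)$;
* (c) $|v_2|/\mu$ leaves $(0.8,2.2)$.

Until $\sigma$, both paths are over the core. By Lemma 5, (5.4) and (2.3), the maximal change of $v_2$ up to time $\sigma\wedge2r^2$ has $L^2$ norm at most
$$C(\lambda/\mu)\sqrt k\,\rho_{k-1}+2\lambda^{5/4}.$$
By (5.2), this is $o(\mu)$. So the probability that (c) causes $\sigma\le2r^2$ is $o(1)$.

With probability at least $c$, the path $X$ hits $\partial D$ at a time $T'\le r^2$, with $\hat X$ staying in $B(q,r/2)$ until then. Condition on the past at $T'$, and suppose $T'<\sigma$. By the first inequality in (5.5), $v_3\le2\varepsilon\lambda$ on $[T',\sigma]$. Let
$$\mathcal G=\{x\in D:h(x)\le\lambda,\ \operatorname{dist}(x_2/\mu,\pi\mathbb Z)\le0.1\}.$$
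If $X\in\mathcal G$ during $[T',\sigma]$, then $\operatorname{dist}(Y_2/\mu,\pi\mathbb Z)\ge0.7$. So (5.4) gives $|B_1^k(X)-B_1^k(Y)|\ge c\varepsilon$ at those times.

Put $t_0=r^2/k$. Since $|v_1|\le\rho_{k-1}$ until $\sigma$, Lemma 5 and Itô's isometry yield
$$E\int_{T'}^{\sigma\wedge(T'+t_0)}1_{\mathcal G}(X)\,dt\le C\rho_{k-1}^2/\varepsilon^2=C\lambda r/k=o(\lambda\sqrt{t_0}).$$
Since $\mu\ll\sqrt{t_0}$, (2.1) shows that the expected time spent in $\mathcal G$ during $[T',T'+t_0]$ is at least $c\lambda\sqrt{t_0}$. By (2.3), the part after $\sigma$ contributes at most $C\lambda\sqrt{t_0}\,P(\sigma<T'+t_0)$. Hence the conditional probability of $\sigma<T'+t_0$ is at least $c$.

By (2.2), alternative (b) occurs in this interval with probability $O(e^{-ck})$. We have already bounded the probability of (c). So (a) occurs by time $2r^2$ with probability at least $c$. Combining the three steps proves (5.6). ∎

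### 5.4 Verification of (H)

Take $\delta=\rho_m$ and $\eta=\rho_n$, with $n>m$ large. An admissible pair is in state $n$. Indeed, $x_3\le b\eta$ and $y_3\ge-\operatorname{dist}(\hat y,K)\ge-b\eta-|\hat v|$.

For $k=n,n-1,\dots,m+1$ in turn, run until state $k-1$ is reached. If this does not happen within time $r_{k-1}^2$, abandon the procedure. Let $\tau$ be the total duration. Let $p_k$ be the probability that the procedure reaches state $k$, so that $p_n=1$.

Lemma 6 gives $p_k\le p_m\prod_{j=m+1}^kM_j^{3/4}\le p_mr_{k+1}^{-3/4}$. By (2.3),
$$\eta+EA_\tau\le C\sum_{k=m+1}^np_kr_{k-1}\le Cp_m\sum_{k>m}r_{k-1}r_{k+1}^{-3/4}.$$
The series converges, and $p_m\le P(S_\delta\le\tau)$. Taking $m$ large proves (H).

Finally, regard $\Phi$ as a function of $d-1$ variables and multiply it by a smooth cutoff equal to one near $(\hat z,0)$. Insert the resulting graph into a flat part of the boundary of a smooth bounded domain. Proposition 4 gives Theorem 2. ∎

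## 6. Proof of Theorem 1

### 6.1 The domain

Identify $\mathbb R^2$ with $\mathbb C$, and let $\mathbb H$ be the upper half-plane. Fix $\alpha\in(\pi/4,\pi/3)$ with $\tan\alpha\le\kappa$. Choose an odd function $\theta_*\in C_c^\infty(-1,1)$ with $|\theta_*|\le\alpha$ and $\theta_*=\alpha$ on $[1/4,3/4]$. Put
$$F_*(z)=\frac1\pi\int\frac{\theta_*(t)}{t-z}\,dt,\qquad F_k(z)=\sum_{q\in Q_k}F_*\Big(\frac{z-q}{r_k}\Big),\qquad F=\sum_kF_k.$$
The function $F_*$ is smooth on $\overline{\mathbb H}$, with $\operatorname{Im}F_*=\theta_*$ on $\mathbb R$. Since $\int\theta_*=0$, we have $|F_*|\le C(1+|z|)^{-2}$ and $|F_*'|\le C(1+|z|)^{-3}$. It follows that
$$\sum_k|F_k|\le C,\qquad|F_k(z)|\le\frac{Cr_k}{\operatorname{Im}z},\qquad|F'|\le\frac C{r_k}\ \text{ on }\overline{\mathbb H}\cap B(q,5r_k),\ q\in Q_k. \tag{6.1}$$

For the first bound, note that
$$|F_k(z)|\le C(1+\operatorname{dist}(z,Q_k)/r_k)^{-2}+Ck^{-8},$$
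and that by (L1) at most one level has $\operatorname{dist}(z,Q_k)<k^2r_k/2$. The second bound follows by summing over the lattice. For the third, a level $j\le k$ contributes at most $C/r_j$, and by (L1) a level $j>k$ contributes at most $Cr_j/r_k^2$.

The *patches* $[q-r_k,q+r_k]$ are disjoint. So $\operatorname{Im}F$ is the Poisson extension of a function bounded by $\alpha$ that vanishes off the patches. Define
$$g(z)=\int_0^ze^{F(w)}\,dw.$$
Every difference quotient of $g$ has argument in $[-\alpha,\alpha]$ and modulus between $c$ and $C$. Thus $g$ is a bi-Lipschitz conformal map of $\mathbb H$ onto a graph domain $D$ with Lipschitz constant at most $\tan\alpha$. Off the images of the patches, the boundary has slope zero almost everywhere. Put $\Gamma=g(K)$.

For a synchronous coupling, write
$$Z=g^{-1}(X),\qquad Z'=g^{-1}(Y),\qquad\Delta=Z-Z'=U+\mathrm iV.$$
We verify (H) with $s=|\Delta|\asymp|v|$.

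By conformal invariance of the Dirichlet integral, $Z$ is RBM in $\mathbb H$, time-changed at a rate bounded above and below. Itô's formula in the interior identifies its martingale part:
$$dZ=e^{-F(Z)}dW+\mathrm i\,d\tilde\ell,$$
where $\tilde\ell$ is nondecreasing and increases only when $Z\in\mathbb R$. This holds from every starting point because the transition kernels have densities.

Consequently $U$ is a martingale. The martingale parts of $U$ and $V$ are orthogonal and have equal quadratic variations. The finite variation part of $V$ satisfies $V(d\tilde\ell-d\tilde\ell')\le0$. So, whenever $\Delta$ is bounded up to a stopping time $\tau$,
$$E|\Delta_\tau|^2\le|\Delta_0|^2+2E\langle U\rangle_\tau\le|\Delta_0|^2+2EU_\tau^2. \tag{6.2}$$

### 6.2 Reversing the order

Say that a *reversal* occurs by time $t$ if, on some interval $[0,t']$ with $t'\le t$, we have $c|\Delta_0|\le|\Delta|\le C|\Delta_0|$ and $U$ takes both values $\pm c|\Delta_0|$.

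Put
$$R_k=ar_k,\qquad\delta_k=r_kM_k^{-1/8}.$$
Here $a\in(0,1/2)$ is a small constant depending only on $\alpha$. It is chosen so that, in the steering arguments below, $Y$ avoids the boundary whenever $X$ is steered away from it. Note that $R_{k+1}\ll\delta_k\ll R_k$.

**Lemma 7.**

*(i) If $q\in Q_j$, $|Z_0-q-\mathrm ir_j|\le r_j/2$ and $0<|\Delta_0|\le R_j$, then a reversal occurs by time $Cr_j^2$ with probability at least $c$.*

*(ii) If $k$ is large, $R_{k+1}\le|\Delta_0|\le R_k$ and $\operatorname{dist}(Z_0,K)\le kr_k$, then a reversal occurs by time $M_k^Cr_k^2$ with probability at least $M_k^{-C}$.*

**Proof.** (i) The images of the intervals $q\pm r_j[1/4,3/4]$ are straight segments with directions $e^{\pm\mathrm i\alpha}$. Near the middle of each, $D$ is a half-disc of radius $cr_j$.

While both paths are in such a half-disc, the tangential component of $v$ is constant, and the absolute value of its normal component is nonincreasing. Once $W$ has moved far enough towards the wall, both paths lie on the wall. So pressing the pair against a segment replaces $v$ by its orthogonal projection on that segment.

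One of the two projections of $v_0$ has length at least $c|v_0|$. Steer the pair to that segment and press it against the wall. Then steer it through the interior to the other segment and press again. This requires $W$ to follow a tube of width $cr_j$ and length $Cr_j$, which has probability at least $c$.

After the two pressings, $v$ equals first $ue^{\pm\mathrm i\alpha}$ and then $u\cos(2\alpha)e^{\mp\mathrm i\alpha}$, where $u$ is real and $|u|\ge c|v_0|$. At both times $\Delta$ is real. Since $\cos2\alpha<0$, its two values have opposite signs.

(ii) Put $r=|v_0|$ and run for a small fixed multiple of $r^2$. By (2.1) and (2.2), with probability at least $1/2$ both paths move less than $r/4$ and end at height at least $cr$. Now let $W$ follow a thin vertical tube until $X$ has height $Cr$. This has probability at least $c$ and leaves $v$ unchanged.

By (L2), there is $q\in Q_k$ within $Ck^4r_k$ of $Z$. Steer $Z$ up, across, and down to $q+\mathrm ir_k$, using $O(\log M_k)$ balls. Then apply (i). ∎

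The next lemma is the key estimate. Its constant is independent of $k$, although the patches become sparse as $k$ grows.

**Lemma 8.** *Let $k$ be large, $U_0=\delta_k$ and $|V_0|\le\delta_k/10$, with $Z_0$ arbitrary. With probability at least $c$, either $U$ reaches $-c\delta_k$ or $|\Delta|$ reaches $R_k$, before $|\Delta|$ falls below $c\delta_k$. The same holds with $-U$ in place of $U$.*

**Proof.** Let $S$ be the first time that $|\Delta|=R_k$. A *zone* is a set $\{z\in\overline{\mathbb H}:|z-q|\le3r_j\}$ with $q\in Q_j$ and $j\le k$.

It suffices to show that, with probability at least $c$, we keep $|\Delta|\ge c\delta_k$ until either $S$ occurs or
$$|Z-q|\le4r_j,\quad\operatorname{Im}Z\ge cr_j\quad\text{for some }q\in Q_j,\ j\le k. \tag{6.3}$$
From such a position we can steer to the disc in Lemma 7(i) and apply that lemma. The constant in (6.3) will not depend on $a$.

*Case 1: $Z_0$ lies in a zone.* Let $\sigma$ be the minimum of $S$ and the exit time of $Z$ from $B(q,4r_j)$. By (6.1), $d\langle U\rangle\le Cr_j^{-2}|\Delta|^2dt$ until $\sigma$. By (6.2) and Gronwall's lemma,
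$$E\langle U\rangle_{\sigma\wedge ur_j^2}\le Cu\delta_k^2\qquad(0<u\le1).$$
Fix $u$ small. Except with probability $1/4$, $U$ stays above $\delta_k/2$ until $\sigma\wedge ur_j^2$ and $Z$ stays in $B(q,4r_j)$ until $ur_j^2$. By (2.1), $\operatorname{Im}Z_{ur_j^2}\ge cr_j$ except with probability $1/4$. This settles Case 1.

*Case 2: $Z_0$ lies in no zone.* Let $T$ be the hitting time of the union of the zones, which is finite by recurrence. Since $|\arg v_0|\le\pi/3+1/10$, we have $\operatorname{Re}v_0\ge c\delta_k$. We claim that
$$E\sup_{t\le T\wedge S}|\operatorname{Re}(v_t-v_0)|=o(\delta_k). \tag{6.4}$$

Let $g_k'=\exp(\sum_{j\le k}F_j)$ and $F_{>k}=\sum_{j>k}F_j$. Before $T\wedge S$, neither $Z$ nor $Z'$ touches a patch of level at most $k$. Elsewhere on $\mathbb R$, $g_k'$ is real. Itô's formula for $\operatorname{Re}g_k(Z)$ therefore gives, up to $T\wedge S$,
$$\operatorname{Re}(X_t-X_0-W_t)=\operatorname{Re}\Big[(g-g_k)(Z_t)-(g-g_k)(Z_0)+\int_0^t(e^{-F_{>k}(Z)}-1)\,dW\Big]. \tag{6.5}$$
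The same identity holds for $Y$.

By (6.1), both $|g'-g_k'|$ and $|e^{-F_{>k}}-1|$ are at most $C(r_{k+1}/\operatorname{Im}z)^{1/4}$. In particular, $g-g_k$ is $3/4$-Hölder with constant $Cr_{k+1}^{1/4}$. Also $E\int_0^t(\operatorname{Im}Z_u)^{-1/2}du\le Ct^{3/4}$, by (2.1). So, from any starting point, the expected supremum over $[0,t]$ of the absolute value of the right side of (6.5) is at most
$$Cr_{k+1}^{1/4}t^{3/8}. \tag{6.6}$$

Before $T\wedge S$, the coordinate $\operatorname{Re}v$ changes only when $Z$ is within $r_k$ of the set of centres of level greater than $k$. Whenever $Z$ is that close and no block is running, start a time block of length $k^8r_k^2$.

At the start of a block, (L2) provides a zone within distance $Ck^4r_k$. By (2.1), the block ends in that zone with conditional probability at least $ck^{-8}$. So on average at most $Ck^8$ blocks start before $T$. By (6.6), the left side of (6.4) is at most $Ck^{11}r_kM_k^{-1/4}=o(\delta_k)$. This proves the claim.

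If $T<S$, then $|Z_T-q|=3r_j$ for some zone. With probability at least $1/2$, $Z$ then reaches height $cr_j$ while moving less than $r_j$. Meanwhile, unless $S$ occurs, the two paths touch only horizontal parts of the boundary, so $\operatorname{Re}v$ is unchanged. Together with (6.4), this settles Case 2.

The proof for $-U$ is identical. ∎

### 6.3 Cost and gain at one scale

Fix an integer $N\ge2$ and put $e_k=M_k^{-N}R_k$. Let $\tau_k$ be the first time that $|\Delta|\notin(e_k,R_k)$.

**Lemma 9.** *There is $\beta\in(0,1)$ such that the following hold for all $k$ sufficiently large, depending on $N$.*

*(i) From every starting pair, $\tau_k<\infty$ a.s. and $EA_{\tau_k}\le M_k^{C_N}r_k$.*

*(ii) If $|\Delta_0|\le R_{k+1}$, then*
$$E\big[|U_{\tau_k}|;\,|\Delta_{\tau_k}|=R_k\big]\ge(1+\beta)|U_0|-2e_k.$$

**Proof.** (i) Before $\tau_k$, start a block of length $M_k^Cr_k^2$ whenever $X\in\Gamma$ and no block is running. Lemma 7(ii) applies at some level between $k$ and $k+N$. So in each block, with conditional probability at least $M_k^{-C}$, either $\tau_k$ occurs or $U$ moves by $ce_k$. By Doob's inequality, the quantity
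$$1_{\{\tau_k\text{ occurs in the block}\}}+R_k^{-2}\cdot\big(\text{increase of }\langle U\rangle_{\cdot\wedge\tau_k}\text{ in the block}\big)$$
has conditional mean at least $M_k^{-C_N}$. Its sum over all blocks has mean at most $2$.

The expected number of blocks is therefore at most $2M_k^{C_N}$, and (2.3) gives the bound on $EA_{\tau_k}$. Since $Z$ is recurrent and $K$ has positive length, $Z$ visits $K$ at arbitrarily large times. Hence $\tau_k<\infty$ a.s.

(ii) We may assume $U_0>e_k$: the case $U_0<-e_k$ is symmetric, and otherwise the right side is nonpositive. Let $\sigma$ be the exit time of $(U,V)$ from the rectangle $(e_k,\delta_k)\times(-\delta_k/10,\delta_k/10)$. Then $\sigma\le\tau_k$.

With $w=5\pi/\delta_k$, the function $\sinh(w(U-e_k))\cos(wV)$ is harmonic in the rectangle and decreasing in $|V|$. It is therefore a submartingale until $\sigma$. It vanishes on three sides and is at most $\sinh5\pi$ on the fourth. As $|V_0|=o(\delta_k)$, we get
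$$P(U_\sigma=\delta_k)\ge c(U_0-e_k)/\delta_k. \tag{6.7}$$

We next show that, from any pair with $U=\delta_k$ and $|V|\le\delta_k/10$,
$$E|U_{\tau_k}|\ge(1+c)\delta_k. \tag{6.8}$$
One of the two alternatives in Lemma 8 occurs by time $\tau_k$ with probability at least $c/2$.

In the first case, stop $U$ when it reaches $-c\delta_k$, or at $\tau_k$ if that comes first. The stopped value has mean $\delta_k$, and its negative part has mean at least $c^2\delta_k/2$. Since $|U|$ is a submartingale, (6.8) follows.

In the second case, (6.2) gives $cR_k^2/2\le2\delta_k^2+2R_kE|U_{\tau_k}|$. This implies (6.8) because $\delta_k\ll R_k$.

Combining (6.7), (6.8) and the submartingale property,
$$E|U_{\tau_k}|\ge E|U_\sigma|+c\delta_kP(U_\sigma=\delta_k)\ge U_0+\beta(U_0-e_k).$$
Exit through the inner circle contributes at most $e_k$ to the left side. ∎

### 6.4 Verification of (H)

Given $b$ and $\nu$, take $m$ large and $\delta=R_{m+2}$. Let $\eta\le\nu$ and start from an admissible pair. If $|\Delta_0|\ge\delta$, take $\tau=0$. Otherwise choose $n>m$ with $R_{n+2}\le|\Delta_0|<R_{n+1}$.

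*Initial step.* Lemma 7(ii) applies at level $n+1$. Run until $|U|\ge c|\Delta_0|$, or $|\Delta|=R_n$, or the time allowed in that lemma has passed. Let $u_n$ be the mean of $|U|$ at the end. Then
$$u_n\ge M_n^{-J}R_n$$
for a fixed integer $J\ge1$. The expected increase of $A$ is at most $M_n^CR_n$. We now fix $N=J+2$.

*Trials.* For $k=n-1,\dots,m$ in turn, run according to the rule $\tau_k$. Trial $k$ succeeds if it ends with $|\Delta|=R_k$. Stop at the first failure or after trial $m$, and let $\tau$ be the total duration.

Let $p_k$ be the probability that trial $k$ is performed and succeeds, with $p_n=1$. Put $P_k=p_kR_k$. Let $u_k$ be the expectation of $|U|$ at the end of trial $k$, restricted to that event. Lemma 9(ii) and (6.2) give
$$u_k\ge(1+\beta)u_{k+1}-2M_k^{1-N}P_{k+1},\qquad P_k\le3P_{k+1}/M_k+2u_k.$$

We claim that, for $m\le k<n$,
$$u_k\ge(1+\beta/2)u_{k+1},\qquad P_k\le M_k^Ju_k. \tag{6.9}$$
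The second inequality holds at $k=n$. If it holds at $k+1$, then $P_{k+1}\le2M_k^Ju_{k+1}$. Hence $u_k\ge(1+\beta-4/M_k)u_{k+1}$, and then $P_k\le(6M_k^{J-1}+2)u_k$. For large $m$, this proves (6.9) by downward induction.

Now use Lemma 9(i), (6.9), $\eta\le P_n$ and $u_m\le p_mR_m$:
$$\eta+EA_\tau\le\sum_{k=m}^nM_k^CP_k\le p_mR_m\sum_{k\ge m}M_k^{C+J}(1+\beta/2)^{m-k}\le Cp_mR_mM_m^{C+J}.$$
The last step uses $M_k\le CM_me^{2\sqrt{k-m}}$. Since $R_mM_m^{C+J}\to0$ and $p_m\le P(S_\delta\le\tau)$, condition (H) follows.

Finally, take an arc of $\partial D$ that contains $z$ in its interior and ends inside horizontal segments. Close it up by a smooth arc to obtain a bounded domain that agrees with $D$ near $z$. Proposition 4 gives Theorem 1. ∎

## 7. Proof of Theorem 3

Uniqueness is a local question and is trivial away from the boundary. Near a boundary point we use the harmonic coordinates of [BB08, Lemmas 3.1–3.3]. Those lemmas rest on Schauder estimates and hold for every $\gamma\in(0,1)$. The restriction $\gamma>1/2$ is needed only later in that paper.

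For $\gamma=1/2$, they give a one-to-one change of variables onto a neighbourhood of $0$ in $\{y_d\ge0\}$. Under it, each solution of (1.1) satisfies locally
$$dY=\sigma(Y)\,dW+e_d\,dL.$$
Here $L$ is nondecreasing and increases only when $Y_d=0$. The matrix $\sigma$ is bounded, its last row has length at least $c$, and $|\nabla\sigma(y)|\le Cy_d^{-1/2}$. In a small half-ball it follows that
$$|\sigma(y)-\sigma(y')|^2\le\frac{C|y-y'|^2}{y_d+|y-y'|}. \tag{7.1}$$
To see this, integrate along the segment if $y_d\ge2|y-y'|$. Otherwise, first raise both points by $|y-y'|$.

Let $Y,Y'$ be two solutions with the same starting point and noise. Let $\tau$ be the minimum of a fixed $t\le1$ and their exit times from the half-ball. For small $\eta>0$, put
$$R=(|Y-Y'|^2+\eta^2)^{1/2},\qquad h=Y_d,\qquad w=h+R,\qquad u=\log(1/R).$$
We take the half-ball so small that $1\le\log(1/w)\le u$.

By (7.1) and Itô's formula, $dR=dN+f\,dt-d\Lambda$, where $N$ is a martingale and
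$$d\langle N\rangle\le\frac{CR^2}w\,dt,\qquad|f|\le\frac{CR}w,\qquad0\le d\Lambda\le dL+dL'.$$
The measure $d\Lambda$ is carried by $\{h\le R\}$. The function $-\log\log(1/R)$ is increasing and concave in our range, with derivative $1/(Ru)$. Hence
$$E\big[\log\log(1/\eta)-\log u_\tau\big]\le CI,\qquad I:=E\int_0^\tau\frac{dt}{uw}<\infty. \tag{7.2}$$

We bound $I$ uniformly in $\eta$. The function $\psi(h,R)=w\log w/u$ satisfies
$$|\psi|,|\psi_h|\le1,\quad\psi_{hh}=\frac1{uw},\quad|\psi_R|\le\frac{2w}R,\quad|\psi_{hR}|\le\frac2{uR},\quad|\psi_{RR}|\le\frac{Cw}{R^2}.$$
Apply Itô's formula to $\psi(h,R)$.

* The $\psi_{hh}$ term contributes at least $cI$ in expectation.
* The terms $\psi_Rf\,dt$ and $\psi_{RR}\,d\langle N\rangle$ are $O(dt)$.
* The mixed term is $O((uw)^{-1/2})\,dt$.
* The boundary terms are $O(dL+dL')$, since $w\le2R$ on the support of $d\Lambda$.

The equation for the last coordinate gives $EL_\tau+EL'_\tau\le C$. Therefore $cI\le C+C\sqrt I$, so $I\le C$ independently of $\eta$.

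The random variable on the left of (7.2) is nonnegative. As $\eta\to0$, it tends to infinity on $\{Y_\tau\ne Y'_\tau\}$. By Fatou's lemma, $Y_\tau=Y'_\tau$ a.s. Since $t$ is arbitrary, local pathwise uniqueness follows. Restarting at successive exit times gives global pathwise uniqueness. Weak existence and the Yamada–Watanabe argument then give strong existence. ∎
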